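# Quantum Gibbs states are globally Markov at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global Markov conjecture for quantum Gibbs states. Let $H$ be a local Hamiltonian of bounded interaction degree, and partition the system into regions $A$ and $C$ and a buffer $B$ of width $r$. At every inverse temperature $\beta$,
$$I(A:C|B)\le 19\,\beta\,\min\{|\partial A|,|\partial C|\}\,e^{-r/\xi},$$
where $\xi$ depends only on $\beta$ and the degree. On $D$-dimensional lattices one can take $\xi=O(1+\beta)$, at the cost of a factor polynomial in $\beta$. Beyond one dimension, the best previous bound valid at all temperatures had a prefactor exponential in the boundary size. The proof rests on an entropy inequality obtained by interpolating between the Belavkin–Staszewski recovery operator of Bluhm and Capel and the Petz recovery map.

## 1. Introduction

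### 1.1 Setting

Let $\Lambda$ be a finite set of sites, each carrying a finite-dimensional Hilbert space. Write $\mathcal A_X$ for the operators supported in $X\subseteq\Lambda$. We use natural logarithms, the operator norm $\|\cdot\|$, and unnormalized Schatten norms $\|\cdot\|_p$. Let
$$H=\sum_\gamma h_\gamma,\qquad 0\ne h_\gamma=h_\gamma^*\in\mathcal A_{\Lambda_\gamma},\qquad \rho=\frac{e^{-\beta H}}{Z},\qquad Z=\operatorname{tr}e^{-\beta H},$$
where the sum is finite, the supports $\Lambda_\gamma$ are nonempty, and $\beta>0$.

Write $\gamma'\sim\gamma$ if $\Lambda_{\gamma'}\cap\Lambda_\gamma\neq\emptyset$. This defines the *overlap graph*. We say that $H$ has *degree at most $d$* if each term overlaps at most $d$ terms, itself included. The boundary $\partial X$ is the set of terms whose support meets both $X$ and $\Lambda\setminus X$. Put
$$J=\max_\gamma\sum_{\gamma'\sim\gamma}\|h_{\gamma'}\|,\qquad v(X)=\sum_{\gamma\in\partial X}\|h_\gamma\|.$$

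Let $X^{(0)}=X$, and let $X^{(k+1)}$ be the union of $X^{(k)}$ with all supports that meet it. A partition $\Lambda=A\sqcup B\sqcup C$ has *a buffer of width $r$* if $A^{(r)}\cap C=\emptyset$. This condition is symmetric in $A$ and $C$. For a lattice Hamiltonian of range $R_0$, it holds for every integer $0\le r<\operatorname{dist}(A,C)/R_0$.

With $S$ the von Neumann entropy, the conditional mutual information is
$$I(A:C|B)=S(AB)+S(BC)-S(B)-S(ABC).$$

### 1.2 The problem and previous results

For classical and commuting Hamiltonians, $I(A:C|B)=0$ as soon as $r\ge1$ [2]. The *global Markov conjecture* asserts an approximate version for noncommuting Hamiltonians: at every temperature, $I(A:C|B)$ decays superpolynomially in $r$, with a prefactor polynomial in $|A|$ and $|C|$. The conjecture goes back to Kuwahara, Kato and Brandão [3]. Chen and Rouzé [4] state it in this form as an open problem.

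It was known in the following cases.

- **One dimension**, at all temperatures: Kato and Brandão [5], and Kuwahara [6] with exponential decay.
- **Under mixing or clustering hypotheses**: Kato and Kuwahara [7], and Rosa-Ruiz, Scandi, Capel and Alhambra [8].
- **High temperature**: Bakshi, Liu, Moitra and Tang [9]. Kim, Yang and Lee [10] obtain a prefactor linear in the boundary, and also allow $ABC\ne\Lambda$.

At arbitrary temperature in higher dimensions, the known bounds have exponential prefactors. In the table, $c_1,c_2>0$ depend on $\beta$ and on the local parameters.

| Reference | Bound on the conditional mutual information |
|---|---|
| Kuwahara [6] | $c_1\exp\big(c_1(\lvert A\rvert+\lvert C\rvert)-c_2r/\log(2+r)\big)$ |
| Chen and Rouzé [4] | $c_1\lvert A\rvert\lvert C\rvert\exp\big(c_1\min\{\lvert A\rvert,\lvert C\rvert\}-c_2r\big)$ |
| Yang [11] | $c_1\exp\big(c_1\min\{\lvert\partial A\rvert,\lvert\partial C\rvert\}-c_2r\big)$ |

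To shield a cube of side $L$ in $\mathbb Z^D$, the best of these needs a buffer of width of order $L^{D-1}$. We show that width $O(\log L)$ suffices.

### 1.3 New results

**Theorem 1 (global Markov property).** Suppose that $\|h_\gamma\|\le1$ for all $\gamma$ and that $H$ has degree at most $d$, where $d\ge2$. Let $\beta>0$ and $m=\lceil2\beta d\rceil$. Let $\Lambda=A\sqcup B\sqcup C$ have a buffer of width $r$, and put $b=\min\{|\partial A|,|\partial C|\}$.

(i) With $\xi=7(1+\lceil7\log d\rceil)^m$,
$$I(A:C|B)_\rho\le19\,\beta\,b\,e^{-r/\xi}.$$

(ii) Suppose in addition that every ball of radius $k$ in the overlap graph contains at most $\kappa(1+k)^D$ terms, where $D\ge1$. This holds for finite-range Hamiltonians on subsets of $\mathbb Z^D$. Then
$$I(A:C|B)_\rho\le19\,\kappa\,(56Dm)^D\,\beta\,b\,e^{-r/(8m)}.$$

Since $|\partial A|\le d|A|$, this proves the conjecture, with exponential decay. The bounds do not depend on the total volume or on the local dimensions. No clustering, gap or mixing assumption is made. Section 6 shows that the linear dependence on $b$ is optimal, and that the decay length $O(\beta)$ in (ii) is optimal up to logarithmic factors as $\beta\to\infty$.

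As in the conjecture, the three regions must cover the system. Without this, decay fails already for the low-temperature Ising model with $B=\emptyset$.

Theorem 1 follows from a more general inequality.

**Theorem 2.** Let $\Lambda=A\sqcup B\sqcup C$ have a buffer of width $r$. For every positive integer $m\ge2\beta J$ and all integers $0=r_0\le r_1\le\dots\le r_m\le r$,
$$I(A:C|B)_\rho\le\frac{16\beta}{m}\sum_{j=1}^m v\big(A^{(r_{j-1})}\big)\,e^{-(r_j-r_{j-1})/7}.$$

### 1.4 Method and credits

Bluhm and Capel [1] showed that equality in data processing for the Belavkin–Staszewski (BS) relative entropy is governed by the recovery map $X\mapsto\sigma\,\mathcal T^*(\mathcal T(\sigma)^{-1}X)$. For a tripartite state and a partial trace, this map produces the operator
$$\rho_{BC}\,\rho_B^{-1}\,\rho_{AB}.$$
Following Petz [12], they analyse it through the Hilbert–Schmidt contraction $X\mapsto\sigma^{1/2}\mathcal T^*(\mathcal T(\sigma)^{-1/2}X)$. The BS operator was later used for one-dimensional Gibbs states, where it is close to $\rho$ [13].

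Here we use it as a dual witness, and it need not be close to $\rho$. It has the correct marginals on $AB$ and $BC$. Moreover, the contraction shows that its pairing with $PQ$ is at most $\|P\|\|Q\|$ whenever $P\in\mathcal A_{AB}$ and $Q\in\mathcal A_{BC}$.

The proof has three steps.

1. Interpolation starting from the BS operator reduces the problem to finding a holomorphic product $P_{AB}(z)Q_{BC}(z)$ that imitates $e^{-z\beta H/2}$. Only its derivative at $0$ and an upper bound on its Hilbert–Schmidt norm matter (Section 2). Differentiating Hirschman's inequality at the boundary is a technique from recoverability theory [14, 15]; see also the exact identities in [16].
2. A Lieb–Robinson iteration [17], carried out in a Banach algebra of holomorphic functions, gives such a product for a short imaginary-time step (Sections 3 and 4).
3. We multiply $m$ short steps, each cut at a different place inside $B$, and apply Hölder's inequality (Section 5). Reaching low temperature by multiplying high-temperature approximations is an idea from tensor-network constructions [18, 19]. The rearrangement of factors resembles the light-cone argument in [20].

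In particular, we never evolve a local operator for a long imaginary time. Such evolution can diverge with the volume in dimension two and higher [21].

## 2. An entropy inequality from the BS recovery operator

Let $\Sigma=\{z\in\mathbb C:|\operatorname{Re}z|\le1\}$. Call a scalar or matrix function on $\Sigma$ *regular* if it is bounded, continuous, and holomorphic in the interior. Define
$$d\mu(t)=\frac{\pi\,dt}{4\cosh^2(\pi t/2)}.$$
Direct integration gives
$$\int_{\mathbb R} d\mu=1,\qquad\int_{\mathbb R}\cosh(\pi t/2)\,d\mu(t)=\frac\pi2.\tag{1}$$

Hirschman's inequality [22] states that, for a regular scalar function $F$ and $0<\theta<1$,
$$\log|F(\theta)|\le\frac{\sin\pi\theta}{2}\int_{\mathbb R}\left[\frac{\log|F(it)|}{\cosh\pi t-\cos\pi\theta}+\frac{\log|F(1+it)|}{\cosh\pi t+\cos\pi\theta}\right]dt.$$
Suppose that $F(0)=1$, $|F(it)|\le1$ and $|F(1+it)|^2\le e^{\chi(t)}$, with $\chi\in L^1(\mu)$. Insert these bounds, divide by $\theta$, and let $\theta\downarrow0$. Dominated convergence gives
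$$2\operatorname{Re}F'(0)\le\int\chi\,d\mu.\tag{2}$$

**Proposition 3.** Let $\rho$ be any positive definite state on $ABC$. Let $P:\Sigma\to\mathcal A_{AB}$ and $Q:\Sigma\to\mathcal A_{BC}$ be regular, with $P(0)=Q(0)=1$. Suppose that for all real $t$,
$$\|P(it)\|\le1,\qquad\|Q(it)\|\le1,\qquad\|P(1+it)Q(1+it)\|_2^2\le e^{\chi(t)},$$
where $\chi\in L^1(\mu)$. Then
$$S(AB)+S(BC)-S(B)+2\operatorname{Re}\operatorname{tr}\big[\rho\,(PQ)'(0)\big]\le\int\chi\,d\mu .$$

*Proof.* Define the regular functions
$$W(z)=\rho_{BC}^{1-z/2}\,\rho_B^{z/2-1}\,\rho_{AB}^{1-z/2},\qquad F(z)=\operatorname{tr}[W(z)P(z)Q(z)].$$
Thus $W(0)$ is the BS operator. Moving $Q$ to the front of the trace and tracing out $A$ and $C$ gives
$$F(z)=\operatorname{tr}_B\Big[\operatorname{tr}_C\big(Q(z)\rho_{BC}^{1-z/2}\big)\;\rho_B^{z/2-1}\;\operatorname{tr}_A\big(\rho_{AB}^{1-z/2}P(z)\big)\Big].\tag{3}$$

*At the origin.* The three factors in (3) equal $\rho_B$, $\rho_B^{-1}$ and $\rho_B$. Hence $F(0)=1$, and the product rule gives
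$$F'(0)=\tfrac12\big(S(BC)-S(B)+S(AB)\big)+\operatorname{tr}\big[\rho\,(P'(0)+Q'(0))\big].\tag{4}$$

*On the imaginary axis.* Consider the map $U(Y)=\rho_{AB}^{1/2}\rho_B^{-1/2}Y$ from Hilbert–Schmidt operators on $B$ to those on $AB$. This is the map of [1, Proposition 4.1] for a partial trace. It is an isometry, because $\operatorname{tr}_A(\rho_B^{-1/2}\rho_{AB}\rho_B^{-1/2})=1_B$. So for every operator $O$ on $AB$,
$$\big\|\rho_B^{-1/2}\operatorname{tr}_A(\rho_{AB}O)\big\|_2=\big\|U^*(\rho_{AB}^{1/2}O)\big\|_2\le\|\rho_{AB}^{1/2}O\|_2\le\|O\|.$$
Exchanging $A$ with $C$ and taking adjoints, for every operator $O'$ on $BC$,
$$\big\|\operatorname{tr}_C(O'\rho_{BC})\rho_B^{-1/2}\big\|_2\le\|O'\|.$$
Take the contractions $O=\rho_{AB}^{-it/2}P(it)$ and $O'=Q(it)\rho_{BC}^{-it/2}$. Then (3) reads
$$F(it)=\operatorname{tr}_B\Big[\big(\operatorname{tr}_C(O'\rho_{BC})\rho_B^{-1/2}\big)\,\rho_B^{it/2}\,\big(\rho_B^{-1/2}\operatorname{tr}_A(\rho_{AB}O)\big)\Big].$$
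By Cauchy–Schwarz, $|F(it)|\le1$.

*On the line $\operatorname{Re}z=1$.* With $s=(1-it)/2$ we have $W(1+it)=\rho_{BC}^s\rho_B^{-s}\rho_{AB}^s$. Here $WW^*$ is a rotated Petz recovery of $\rho_{AB}$. Tracing out $A$ first,
$$\|W(1+it)\|_2^2=\operatorname{tr}\big[\rho_{BC}\,\rho_B^{-s}\rho_{AB}\rho_B^{-\bar s}\big]=\operatorname{tr}_{BC}\rho_{BC}=1.$$
By Cauchy–Schwarz, $|F(1+it)|^2\le e^{\chi(t)}$.

The claim now follows from (2) and (4). ∎

## 3. A Lieb–Robinson bound for holomorphic families

Fix $a>0$ with $aJ\le1/4$. Let $K$ be the sum of any subset of the terms of $H$, and put
$$\tau_z(O)=e^{-azK}Oe^{azK}.$$
We need a strictly local approximation of $\tau_z(h_\gamma)$ whose error remains small after applying $\tau_{-z}$. An operator-norm approximation does not suffice, because $\tau_{-z}$ can greatly amplify an operator with large support.

**Lemma 4.** For every term $h_\gamma$ of $H$ and every integer $k\ge0$, there is a regular function $g_\gamma:\Sigma\to\mathcal A_{\Lambda_\gamma^{(k)}}$, Hermitian on the imaginary axis, such that
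$$\|\tau_{-z}(g_\gamma(z))-h_\gamma\|\le5\,\|h_\gamma\|\,e^{-k/7}\cosh(\pi t/2)\qquad(z=x+it\in\Sigma).\tag{5}$$

*Proof.* **Step 1: short imaginary times.** Expand $\operatorname{ad}_K^n(h_\gamma)$ into nested commutators. In a nonzero nested commutator, the $j$th new term must overlap one of the $j$ terms already present. The possible choices therefore have total norm at most $jJ$, and
$$\|\operatorname{ad}_K^n(h_\gamma)\|\le(2J)^n\,n!\,\|h_\gamma\|.$$
Sum the exponential series for $\tau_x$, and use that $\tau_{it}$ is an isometry. This gives
$$\|\tau_z(h_\gamma)\|\le2\|h_\gamma\|\qquad(z\in\Sigma).\tag{6}$$

Let $\sum'$ denote the sum over the terms $\gamma'\sim\gamma$ that occur in $K$. Then
$$\frac{d}{dz}\tau_z(h_\gamma)=-a\sum\nolimits'\,[\tau_z(h_{\gamma'}),\tau_z(h_\gamma)].\tag{7}$$
By (6), the right side has norm at most $8aJ\|h_\gamma\|$ on $\Sigma$. Hence
$$\|\tau_z(h_\gamma)-\tau_{z'}(h_\gamma)\|\le2\,|z-z'|\,\|h_\gamma\|\qquad(z,z'\in\Sigma).\tag{8}$$

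**Step 2: a path of bounded speed from $0$ to $z$.** For $u\ge0$ define the regular functions
$$\psi_u(z)=\frac12\Big[\tan\frac{\pi(z+iu)}4+\tan\frac{\pi(z-iu)}4\Big],\qquad\phi_u(z)=\int_0^u\psi_s(z)\,ds.$$
If $|\operatorname{Re}\omega|\le\pi/4$, then $w=e^{2i\omega}$ has nonnegative real part, and $\tan\omega=i(1-w)/(1+w)$. Together with oddness of the tangent, this gives
$$|\tan\omega|\le1,\qquad|\tan\omega-i|\le2e^{-2\operatorname{Im}\omega},\qquad|\tan\omega+i|\le2e^{2\operatorname{Im}\omega}.$$
Also, $\operatorname{Re}\tan\omega$ has the sign of $\operatorname{Re}\omega$. Thus, for $z=x+it\in\Sigma$, the number $\operatorname{Re}\psi_u(z)$ has the sign of $x$, and
$$|\psi_u(z)|\le1,\qquad|\psi_u(z)|\le2e^{-\pi u/2}\cosh(\pi t/2).\tag{9}$$

We have $\phi_u(0)=0$, and
$$\frac{d}{dz}\phi_u(z)=\frac1{2i}\Big[\tan\frac{\pi(z+iu)}4-\tan\frac{\pi(z-iu)}4\Big].$$
The right side tends to $1$ as $u\to\infty$, uniformly on compact subsets of $\Sigma$. Hence $\phi_u(z)\to z$, and $z-\phi_u(z)=\int_u^\infty\psi_s(z)\,ds$. The sign property and (9) now give
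$$\phi_u(z)\in\Sigma,\qquad \phi_u(z)-z\in\Sigma,\qquad|\phi_u(z)-z|\le\frac4\pi e^{-\pi u/2}\cosh(\pi t/2).\tag{10}$$

**Step 3: the iteration.** Let $\mathfrak B$ be the algebra of regular functions $\Sigma\to\mathcal A_\Lambda$, with norm
$$\|f\|_{\mathfrak B}=\sup_{z\in\Sigma}\|\tau_{-z}(f(z))\|.$$
This norm is submultiplicative, because each $\tau_{-z}$ is an algebra automorphism. In finite dimension it is equivalent to the supremum norm, so $\mathfrak B$ is a Banach algebra. We use this equivalence only for completeness and continuity, never in an estimate.

Let $\mathfrak B(X)$ be the closed subalgebra of $\mathcal A_X$-valued functions. Multiplication by $\psi_s$ preserves $\mathfrak B(X)$, and by (9) it does not increase the norm.

Put $f_\gamma^u(z)=\tau_{\phi_u(z)}(h_\gamma)$. By (6) and (10),
$$\|f_\gamma^u\|_{\mathfrak B}\le2\|h_\gamma\|\qquad\text{for all }u\ge0.\tag{11}$$
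By (7),
$$f_\gamma^u=h_\gamma-a\sum\nolimits'\int_0^u\psi_s\,[f_{\gamma'}^s,f_\gamma^s]\,ds,\tag{12}$$
where $h_\gamma$ denotes the constant function. The integrand is continuous as a $\mathfrak B$-valued function of $s$. Indeed, $\psi_s$ and $\phi_s$ are Lipschitz in $s$ uniformly on $\Sigma$, and (8) applies.

Define
$$\eta_k(u)=\max_\gamma\frac{\operatorname{dist}_{\mathfrak B}\big(f_\gamma^u,\ \mathfrak B(\Lambda_\gamma^{(k)})\big)}{\|h_\gamma\|}.$$
By (11), $\eta_k(u)\le2$. In computing the distance we may restrict to approximants $y_\gamma$ with $\|y_\gamma\|_{\mathfrak B}\le4\|h_\gamma\|$, since any other approximant is worse than $0$.

Let $\gamma'\sim\gamma$, and take such approximants $y_\gamma\in\mathfrak B(\Lambda_\gamma^{(k)})$ and $y_{\gamma'}\in\mathfrak B(\Lambda_{\gamma'}^{(k)})$. Their commutator lies in $\mathfrak B(\Lambda_\gamma^{(k+1)})$, and
$$[f^s_{\gamma'},f^s_\gamma]-[y_{\gamma'},y_\gamma]=[f^s_{\gamma'}-y_{\gamma'},f^s_\gamma]+[y_{\gamma'},f^s_\gamma-y_\gamma].$$
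It follows that
$$\operatorname{dist}_{\mathfrak B}\big([f_{\gamma'}^s,f_\gamma^s],\ \mathfrak B(\Lambda_\gamma^{(k+1)})\big)\le(4+8)\,\eta_k(s)\,\|h_{\gamma'}\|\|h_\gamma\|.$$
Distance to a subspace is a continuous seminorm. Applying this seminorm to (12) gives
$$\eta_{k+1}(u)\le12aJ\int_0^u\eta_k(s)\,ds\le3\int_0^u\eta_k(s)\,ds.$$
By induction, $\eta_k(u)\le2(3u)^k/k!$.

**Step 4: conclusion.** Choose $u=k/10$. Then
$$\eta_k(u)\le2(3e/10)^k\le2e^{-k/7},\qquad e^{-\pi u/2}\le e^{-k/7}.$$
Pick $y\in\mathfrak B(\Lambda_\gamma^{(k)})$ with $\|y-f_\gamma^u\|_{\mathfrak B}\le2.4\,e^{-k/7}\|h_\gamma\|$. By (8) and (10),
$$\|\tau_{-z}(f_\gamma^u(z))-h_\gamma\|=\|\tau_{\phi_u(z)-z}(h_\gamma)-h_\gamma\|\le\frac8\pi\,e^{-k/7}\cosh(\pi t/2)\,\|h_\gamma\|.$$
Since $2.4+8/\pi<5$, the function $y$ satisfies (5).

The function $y^\sharp(z)=y(-\bar z)^*$ is regular and has the same support. It also satisfies (5), because
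$$\tau_{-z}(y^\sharp(z))-h_\gamma=\big(\tau_{\bar z}(y(-\bar z))-h_\gamma\big)^*.$$
So $g_\gamma=(y+y^\sharp)/2$ satisfies (5), and it is Hermitian on the imaginary axis. ∎

## 4. Factorizing one short step

**Lemma 5.** Let $a>0$ satisfy $aJ\le1/4$. Let $X\subseteq\Lambda$, let $\ell\ge0$ be an integer, and put $\varepsilon=6\,v(X)\,e^{-\ell/7}$. There are regular functions
$$L:\Sigma\to\mathcal A_{X^{(\ell)}},\qquad R:\Sigma\to\mathcal A_{\Lambda\setminus X},$$
equal to $1$ at the origin and unitary on the imaginary axis, such that $M=LR$ satisfies
$$\|M'(0)+aH\|\le a\varepsilon\tag{13}$$
and, for all $1\le p<\infty$ and $t\in\mathbb R$,
$$\|M(1+it)\|_p\le\|e^{-aH}\|_p\,\exp\big(a\varepsilon\cosh(\pi t/2)\big).\tag{14}$$

*Proof.* Write $H=H_{\rm in}+H_{\rm out}+V$. The three parts collect the terms supported in $X$, the terms supported in $\Lambda\setminus X$, and the terms in $\partial X$. Put $K=H_{\rm in}+H_{\rm out}$.

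If $\ell\ge1$, apply Lemma 4 with $k=\ell-1$, and set $\widetilde V=\sum_{\gamma\in\partial X}g_\gamma$. If $\ell=0$, set $\widetilde V=0$. In both cases $\widetilde V$ is regular, takes values in $\mathcal A_{X^{(\ell)}}$, and is Hermitian on the imaginary axis. Since $5e^{1/7}<6$, the error $E(z)=\tau_{-z}(\widetilde V(z))-V$ satisfies
$$\|E(x+it)\|\le\varepsilon\cosh(\pi t/2).\tag{15}$$

On the open strip, let $G$ be the holomorphic solution of
$$G'(z)=-a\,G(z)\widetilde V(z),\qquad G(0)=1.$$
It takes values in $\mathcal A_{X^{(\ell)}}$. It is unitary on the imaginary axis, because $\frac d{dt}G(it)=-ia\,G(it)\widetilde V(it)$. Grönwall's inequality on horizontal segments shows that $G$ is bounded. Then $G'$ is bounded too, so $G$ extends to a regular function on $\Sigma$.

Set
$$L(z)=G(z)e^{-azH_{\rm in}},\qquad R(z)=e^{-azH_{\rm out}}.$$
These have the required supports, initial values and unitarity. Their product is $M(z)=G(z)e^{-azK}$, and
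$$M'(z)=-aM(z)\big(K+\tau_{-z}(\widetilde V(z))\big)=-aM(z)\big(H+E(z)\big).\tag{16}$$
At $z=0$, this and (15) give (13).

Now fix $t$ and solve (16) along the segment from $it$ to $1+it$. With $E_x=E(x+it)$, the Dyson series is
$$M(1+it)=M(it)\sum_{n\ge0}(-a)^n\!\!\int\limits_{0<x_1<\dots<x_n<1}\!\! e^{-ax_1H}E_{x_1}e^{-a(x_2-x_1)H}\cdots E_{x_n}e^{-a(1-x_n)H}\,dx,$$
where the $n=0$ term of the sum is $e^{-aH}$.

For $0<s\le1$ we have $\|e^{-asH}\|_{p/s}=\|e^{-aH}\|_p^s$. The time increments in each integrand sum to $1$. By Hölder's inequality and (15), the $n$th integrand therefore has $p$-norm at most
$$\|e^{-aH}\|_p\,\big(\varepsilon\cosh(\pi t/2)\big)^n.$$
The simplex has volume $1/n!$, and $M(it)$ is unitary. Summing over $n$ gives (14). ∎

## 5. Proofs of the theorems

### Proof of Theorem 2

Put $a=\beta/(2m)$, so that $aJ\le1/4$. For $j=1,\dots,m$, apply Lemma 5 with $X=A^{(r_{j-1})}$ and $\ell=r_j-r_{j-1}$. Denote the results by $L_j,R_j,M_j$ and $\varepsilon_j$, and put $\varepsilon=\sum_j\varepsilon_j$.

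The function $L_j$ is supported in $A^{(r_j)}\subseteq AB$. The function $R_j$ is supported in $\Lambda\setminus A^{(r_{j-1})}\subseteq BC$. If $i<j$, then $r_i\le r_{j-1}$, so $L_i$ and $R_j$ have disjoint supports and commute. Therefore
$$M_mM_{m-1}\cdots M_1=(L_m\cdots L_1)(R_m\cdots R_1)=:PQ.$$
The functions $P$ and $Q$ are regular, with values in $\mathcal A_{AB}$ and $\mathcal A_{BC}$ respectively. They equal $1$ at the origin and are unitary on the imaginary axis.

Since $(PQ)'(0)=\sum_jM_j'(0)$, estimate (13) gives
$$2\operatorname{Re}\operatorname{tr}[\rho\,(PQ)'(0)]\ge-\beta\operatorname{tr}(\rho H)-2a\varepsilon.$$
Next, $\|e^{-aH}\|_{2m}^{2m}=\operatorname{tr}e^{-\beta H}=Z$. By Hölder's inequality and (14) with $p=2m$,
$$\|P(1+it)Q(1+it)\|_2^2\le\prod_{j=1}^m\|M_j(1+it)\|_{2m}^2\le Z\exp\big(2a\varepsilon\cosh(\pi t/2)\big).$$

Apply Proposition 3 with $\chi(t)=\log Z+2a\varepsilon\cosh(\pi t/2)$. Using (1), we obtain
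$$S(AB)+S(BC)-S(B)\le\beta\operatorname{tr}(\rho H)+\log Z+(2+\pi)a\varepsilon.$$
For the Gibbs state, $\beta\operatorname{tr}(\rho H)+\log Z=S(ABC)$. Hence
$$I(A:C|B)\le(2+\pi)a\varepsilon=\frac{3(2+\pi)\beta}{m}\sum_{j=1}^m v\big(A^{(r_{j-1})}\big)e^{-(r_j-r_{j-1})/7}.$$
Finally, $3(2+\pi)<16$. ∎

Choosing equally spaced cuts $r_j=j\lfloor r/m\rfloor$, and using $16e^{1/7}<19$, we get
$$I(A:C|B)\le19\,\beta\,\max_{0\le k\le r}v\big(A^{(k)}\big)\;e^{-r/(7m)}.\tag{17}$$

### Proof of Theorem 1

By symmetry, assume $b=|\partial A|$. We have $J\le d$ and $v(X)\le|\partial X|$, so Theorem 2 applies with $m=\lceil2\beta d\rceil$.

A term in $\partial(X^{(1)})$ is not contained in $X^{(1)}$, so it does not meet $X$. It therefore contains a site of $X^{(1)}\setminus X$, and every such site belongs to a term of $\partial X$. By induction, every term of $\partial(A^{(k)})$ lies within distance $k$ of $\partial A$ in the overlap graph.

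(i) Balls of radius $k$ contain at most $d^k$ terms, so $v(A^{(k)})\le b\,d^k$. Put
$$q=1+\lceil7\log d\rceil,\qquad s=\lfloor r/q^m\rfloor,\qquad r_j=q\,r_{j-1}+s.$$
Then $r_m=s(q^m-1)/(q-1)\le r$, and
$$d^{\,r_{j-1}}e^{-(r_j-r_{j-1})/7}=\big(d\,e^{-(q-1)/7}\big)^{r_{j-1}}e^{-s/7}\le e^{-s/7}.$$
Theorem 2 gives $I(A:C|B)\le16\beta b\,e^{-s/7}\le19\beta b\,e^{-r/(7q^m)}$.

(ii) Now $v(A^{(k)})\le\kappa\,b\,(1+r)^D$ for $k\le r$. Maximizing over $r$ shows that
$$(1+r)^De^{-r/(56m)}\le e^{1/(56m)}(56Dm/e)^D\le(56Dm)^D.$$
Insert these two bounds into (17), and use $\frac17-\frac1{56}=\frac18$. ∎

## 6. Consequences and sharpness

**Corollary 6.** Let $H$ and $\xi$ be as in Theorem 1(i).

(a) *Recovery from a logarithmic collar.* Let $A\subseteq\Lambda$, $\epsilon>0$ and $B=A^{(r)}\setminus A$, where $r\ge\xi\log(76\beta|\partial A|/\epsilon^2)$. There is a channel $\mathcal R_{B\to AB}$ such that
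$$\|(\mathcal R\otimes\mathrm{id})(\operatorname{tr}_A\rho)-\rho\|_1\le\epsilon.$$

(b) *No long-range squashed entanglement.* For any regions $A,C$ with $A^{(r)}\cap C=\emptyset$,
$$E_{\rm sq}(\rho_{AC})\le10\,\beta\min\{|\partial A|,|\partial C|\}\,e^{-r/\xi}.$$

*Proof.* (a) Let $C=\Lambda\setminus A^{(r)}$. Fawzi and Renner [23] give a channel $\mathcal R_{B\to AB}$ whose output $\sigma=(\mathcal R\otimes\mathrm{id})(\rho_{BC})$ satisfies $\|\sqrt\rho\sqrt\sigma\|_1^2\ge e^{-I(A:C|B)}$. The Fuchs–van de Graaf inequality then gives $\|\rho-\sigma\|_1\le2\sqrt{I(A:C|B)}$. Apply Theorem 1(i).

(b) Squashed entanglement [24] is half the infimum of $I(A:C|E)$ over extensions of $\rho_{AC}$. Take the Gibbs state as the extension. ∎

For the remaining statements we use the Alicki–Fannes–Winter continuity bound for conditional entropy [25]. Applied to $S(A|B)$ and $S(A|BC)$, it implies
$$|I(A:C|B)_\rho-I(A:C|B)_{\rho'}|\le4\delta\log\dim\mathcal H_A+4\sqrt\delta,\qquad\delta=\tfrac12\|\rho-\rho'\|_1.\tag{18}$$

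**Corollary 7 (exponentially decaying interactions).** Let $\Lambda\subset\mathbb Z^D$, with bounded local dimension. Suppose that each term acts on at most $k_0$ sites. Suppose also that, for every site and every $R_0\ge0$, the terms of diameter at least $R_0$ containing that site have total norm at most $J_0e^{-R_0/\lambda}$. Then, for every $\beta>0$ and every partition $\Lambda=A\sqcup B\sqcup C$ with $A$ and $C$ nonempty,
$$I(A:C|B)\le c_1|A|^2e^{-c_2\sqrt{\operatorname{dist}(A,C)}},$$
where $c_1,c_2>0$ do not depend on $\Lambda$ or on the partition.

*Proof.* Let $s=\operatorname{dist}(A,C)$. The $s$-neighbourhood of $A$ has at most $N=|A|(2s+1)^D$ sites. Delete every term of diameter at least $\sqrt s$ that meets this neighbourhood. Call the resulting Hamiltonian $H'$ and its Gibbs state $\rho'$. Then $\|H-H'\|\le NJ_0e^{-\sqrt s/\lambda}$.

For $H'$, the partition has a buffer of width $r=\lceil\sqrt s\rceil-1$. Also $J\le k_0J_0$, and $v(A^{(k)})\le NJ_0$ for $k\le r$. Thus (17) gives $I(A:C|B)_{\rho'}\le19\beta NJ_0e^{-r/(7m)}$, with $m=\lceil2\beta k_0J_0\rceil$.

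Adding Pinsker's inequality in both directions gives
$$\|\rho-\rho'\|_1^2\le\beta\operatorname{tr}[(\rho'-\rho)(H-H')],$$
so $\|\rho-\rho'\|_1\le\beta\|H-H'\|$. Apply (18), and absorb the powers of $s$ into the exponential. ∎

**Sharpness of the decay length.** Consider the XX chain
$$H=\sum_{j=1}^{n-1}(\sigma_j^+\sigma_{j+1}^-+\sigma_j^-\sigma_{j+1}^+)$$
with $n$ even. Take $A=\{1\}$ and $C=\{n\}$, so that $r=n-2$ and $b=1$.

Put $\theta=\pi/(n+1)$. The Jordan–Wigner transformation gives free fermion modes $\sqrt{2/(n+1)}\sin(jk\theta)$, $1\le k\le n$, with energies $2\cos k\theta$. These energies have modulus at least $2/(n+1)$. The unique ground state $\Omega$ fills the negative modes and has definite particle number. Consequently $\langle\sigma_1^+\rangle_\Omega=0$, and
$$|\langle\sigma_1^+\sigma_n^-\rangle_\Omega|=\frac2{n+1}\Big|\sum_{k=1}^{n/2}(-1)^k\sin^2k\theta\Big|=\frac{1+\sec\theta}{2(n+1)}\ge\frac1{n+1}.$$
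By purity and Pinsker's inequality,
$$I(A:C|B)_\Omega=I(A:C)_\Omega\ge\frac1{2(n+1)^2}.$$

At $\beta_n=3(n+1)\log n$, the Gibbs state satisfies $\frac12\|\rho-\Omega\|_1\le ne^{-2\beta_n/(n+1)}=n^{-5}$. By (18), $I(A:C|B)_\rho\ge1/(4n^2)$ for large $n$. Hence any bound of the form $\operatorname{poly}(\beta)\,b\,e^{-r/\xi(\beta)}$ requires
$$\xi(\beta_n)\ge c\,\beta_n/\log^2\beta_n$$
for some $c>0$ and all large $n$. The decay length in Theorem 1(ii) is therefore optimal up to logarithmic factors.

**Sharpness of the prefactor.** In the same example, $I(A:C|B)_\rho$ is real analytic in $\beta$, and it is positive as $\beta\to\infty$. So for all $\beta$ outside a countable set, it is positive for every even $n$. Place $N$ uncoupled copies of the chain side by side in $\mathbb Z^2$. This leaves $r$ and $d$ unchanged, and multiplies both $b$ and $I(A:C|B)$ by $N$. The factor $b$ in Theorem 1 therefore cannot be replaced by a sublinear function of $b$.

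## References

1. A. Bluhm and Á. Capel, *A strengthened data processing inequality for the Belavkin–Staszewski relative entropy*, Rev. Math. Phys. 32 (2020), 2050005.
2. W. Brown and D. Poulin, *Quantum Markov networks and commuting Hamiltonians*, arXiv:1206.0755.
3. T. Kuwahara, K. Kato and F. G. S. L. Brandão, *Clustering of conditional mutual information for quantum Gibbs states above a threshold temperature*, Phys. Rev. Lett. 124 (2020), 220601, and erratum.
4. C.-F. Chen and C. Rouzé, *Quantum Gibbs states are locally Markovian*, arXiv:2504.02208.
5. K. Kato and F. G. S. L. Brandão, *Quantum approximate Markov chains are thermal*, Commun. Math. Phys. 370 (2019), 117.
6. T. Kuwahara, *Clustering of conditional mutual information and quantum Markov structure at arbitrary temperatures*, arXiv:2407.05835.
7. K. Kato and T. Kuwahara, arXiv:2504.02235 (2025).
8. P. Rosa-Ruiz, M. Scandi, Á. Capel and Á. M. Alhambra, *Static features from mixing in short- and long-range Lindbladians: Markov property and correlations*, arXiv:2606.28054.
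9. A. Bakshi, A. Liu, A. Moitra and E. Tang, *A Dobrushin condition for quantum Markov chains: Rapid mixing and conditional mutual information at high temperature*, STOC 2026.
10. A. D. Kim, T. H. Yang and J. Y. Lee, *High-temperature Gibbs states are uniformly Markovian and trivial*, arXiv:2611.26626.
11. T. H. Yang, *Improved estimate of local Markovianity for quantum Gibbs states*, arXiv:2609.38007.
12. D. Petz, *Monotonicity of quantum relative entropy revisited*, Rev. Math. Phys. 15 (2003), 79.
13. A. Bluhm, Á. Capel and A. Pérez-Hernández, *Exponential decay of mutual information for Gibbs states of local Hamiltonians*, Quantum 6 (2022), 650.
14. M. Junge, R. Renner, D. Sutter, M. M. Wilde and A. Winter, *Universal recovery maps and approximate sufficiency of quantum relative entropy*, Ann. Henri Poincaré 19 (2018), 2955.
15. D. Sutter, M. Berta and M. Tomamichel, *Multivariate trace inequalities*, Commun. Math. Phys. 352 (2017), 37.
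16. T. H. Yang, *Quantum data processing equality*, arXiv:2609.33815.
17. E. H. Lieb and D. W. Robinson, *The finite group velocity of quantum spin systems*, Commun. Math. Phys. 28 (1972), 251.
18. M. B. Hastings, *Solving gapped Hamiltonians locally*, Phys. Rev. B 73 (2006), 085115.
19. A. Molnár, N. Schuch, F. Verstraete and J. I. Cirac, *Approximating Gibbs states of local Hamiltonians efficiently with projected entangled pair states*, Phys. Rev. B 91 (2015), 045138.
20. D. Aharonov, I. Arad, Z. Landau and U. Vazirani, *Quantum Hamiltonian complexity and the detectability lemma*, arXiv:1011.3445.
21. G. Bouch, *Complex-time singularity and locality estimates for quantum lattice systems*, J. Math. Phys. 56 (2015), 123303.
22. I. I. Hirschman, *A convexity theorem for certain groups of transformations*, J. Analyse Math. 2 (1952), 209.
23. O. Fawzi and R. Renner, *Quantum conditional mutual information and approximate Markov chains*, Commun. Math. Phys. 340 (2015), 575.
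24. M. Christandl and A. Winter, *"Squashed entanglement": an additive entanglement measure*, J. Math. Phys. 45 (2004), 829.
25. A. Winter, *Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints*, Commun. Math. Phys. 347 (2016), 291.
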